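\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tG}{\widetilde{\mathcal{G}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Numerical Homogenization at Coarse-Scale Cost]{Numerical Homogenization at Coarse-Scale Cost\\ for Heterogeneous Bulk-Surface Problems}
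\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct and analyze a randomized multiscale method for diffusion problems with rough coefficients in the bulk and on the boundary. It assumes neither periodicity nor scale separation, and it never solves a fine-scale problem. If the coefficients vary on scales down to $\eps$, the solution operator is computed up to an $L^2$-error $H\ge\eps$ with $H^{-d}\eps^{-o(1)}$ coefficient evaluations and arithmetic operations. For fixed $H$, the cost is polylogarithmic in $1/\eps$, whereas every deterministic method needs of order $\eps^{-d}$ evaluations. Lower bounds for randomized methods show that neither the factor $H^{-d}$ nor a power of $\log(1/\eps)$ can be avoided. The results apply to the usual Dirichlet problem as well as to parabolic problems with dynamic boundary conditions.
\end{abstract}
\maketitle

\section{Introduction}
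This paper deals with the computational cost of diffusion problems whose coefficients vary on many scales, in a domain $\Omega\subset\R^d$ and on its boundary. An example is a composite body with a thin heterogeneous coating, which enters the model as a dynamic boundary condition~\cite{KovL17,AltV21}. The desired tolerance $H$ is usually much larger than the smallest length scale $\eps$ of the material. A mesh of width $H$ then suffices to represent the answer, and one would like to compute it at the cost of such a mesh.

Under structural assumptions such as local periodicity, methods with an $\eps$-independent cost are available~\cite{EE03,HoaS05}. For general coefficients, numerical homogenization provides coarse spaces with $\eps$-independent convergence rates. We mention spectral generalized finite elements~\cite{BabL11}, the Localized Orthogonal Decomposition (LOD)~\cite{MalP14}, gamblets~\cite{Owh17}, and the survey~\cite{AltHP21}. Altmann and Verf\"urth~\cite{AltV21} carried the LOD over to heterogeneous dynamic boundary conditions, and the underlying localization has since been sharpened~\cite{HauP23,HauMP26}.

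In all these methods, the rate is independent of $\eps$ but the cost is not. The coarse space comes from local problems on a mesh which resolves the coefficient, and these problems cover the whole heterogeneous region. This takes at least $\eps^{-d}$ operations, or $\eps^{-(d-1)}$ if only the boundary is heterogeneous. Random walks avoid a global mesh, but each path takes of order $\eps^{-2}$ steps, cf.~\cite{EglGMN15}. A logarithmic dependence on the fine scale has recently been obtained with quantum algorithms~\cite{DeiP24,BalDP26}. To our knowledge, no classical method for general coefficients was known whose cost grows more slowly than every power of $1/\eps$.

We show that scale separation is not needed for such a method. For arbitrary uniformly elliptic coefficients with finest scale $\eps$, a randomized algorithm computes the solution operator up to an error $H$ in the $L^2$ operator norm with
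\begin{equation}\label{eq:Theta}
 H^{-d}\,\Theta(H,\eps)\quad\text{operations},\qquad
 \Theta(H,\eps)\coloneqq\Big(\log\frac1{H\eps}\Big)^{C\log\log(1/H)}.
\end{equation}
This count includes the entire offline phase. For $\eps\le H$ we have $\Theta\le\exp(C(\log\log(1/\eps))^2)=\eps^{-o(1)}$. If $\eps$ is any fixed power of $H$, the cost is therefore $H^{-d-o(1)}$, essentially the number of coarse unknowns. A single linear output costs $H^{-2}\Theta$ in every dimension. The exponents $d$ and $2$ do not depend on the contrast. Conversely, every algorithm needs of order $H^{-d}$ and of order $\log^{1/2}(1/\eps)$ coefficient evaluations, and every deterministic one needs of order $\eps^{-d}$.

The method starts from the iteration with the multilevel preconditioner of~\cite{BraPX90}. As in~\cite{KorPY18}, locality comes from taking only $N\simeq\log(1/H)$ steps. One could sample this iteration directly, following von Neumann and Ulam~\cite{ForL50}; see~\cite{AndKP19} for sublinear solvers of this type. The resulting variance bound, however, loses a power of $\log(1/\eps)$ in each of the $N$ steps, which is superpolynomial in $1/H$.

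Our main observation reduces the number of such losses from $N$ to $\log N$. On each mesh level, the effect of all finer levels is described by banded effective kernels, related to those of~\cite{DorE98,GalP17}. A product formula shows that the kernels for fewer than $n$ steps give pointwise access to the $n$-th iterate. The energy product of two such iterates, in turn, gives the kernels for up to $2n$ steps. We estimate this product without bias by a branching process on the tree of mesh cells. The process follows the energy, so that singularities of the solution cause no loss. Several tools used here are classical: the doubling of moments~\cite{WeiWAF06}, recursive recomputation~\cite{Sav70}, nested Monte Carlo estimators~\cite{EHJK19}, and the sampling of trees~\cite{Knu75}.

The paper is organized as follows. Section~\ref{sec:model} introduces the problem and the model of computation. The effective kernels are defined in Section~\ref{sec:multilevel} and sampled in Section~\ref{sec:sampling}. Section~\ref{sec:error} contains the main result, Theorem~\ref{thm:main}, and its consequences. Lower bounds are the subject of Section~\ref{sec:lower}.

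\section{Heterogeneous Bulk-Surface Problems}\label{sec:model}
\subsection{Weak formulation}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain with boundary $\Gamma$ and outer normal $\nu$. We consider
\begin{subequations}\label{eq:model}
\begin{align}
 \dot u-\nabla\cdot(\kappa\nabla u)&=f\quad\text{in }\Omega,\\
 \dot u-\nabla_\Gamma\cdot(a\nabla_\Gamma u)+\nu\cdot\kappa\nabla u&=g\quad\text{on }\Gamma .
\end{align}
\end{subequations}
Here $\kappa$ and $a$ are measurable symmetric matrix fields with eigenvalues in $[\alpha,\beta]$, $\alpha>0$, and $a$ acts on tangent vectors. The model of~\cite{AltV21} has a constant $\kappa$. We normalize $\beta=1$.

Let $X$ be the disjoint union of $\Omega$ and $\Gamma$, equipped with the sum $\mu$ of the volume and surface measures. We set $\HH\coloneqq L^2(X)$ and write $\LL$ for the square integrable vector fields on $X$ which are tangential on $\Gamma$. In both spaces, $(\cdot,\cdot)$ is the inner product and $\|\cdot\|$ the norm. With
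\[
 \VV\coloneqq\{v\in H^1(\Omega): v|_\Gamma\in H^1(\Gamma)\}\subset\HH,\qquad
 \D v\coloneqq(\nabla v,\nabla_\Gamma v)\in\LL,
\]
$A\coloneqq(\kappa,a)$, and $F\coloneqq(f,g)$, the weak form of~\eqref{eq:model} reads
\begin{equation}\label{eq:weak}
 (\dot u,v)+\fa(u,v)=(F,v)\quad\text{for all }v\in\VV,\qquad \fa(u,v)\coloneqq(A\D u,\D v).
\end{equation}
The mean value of $u$ follows directly from the data. We therefore work in the subspace $\HH_0\subset\HH$ of functions with mean zero, with orthogonal projection $\cM$. The solution operator $\cG\colon\HH\to\VV\cap\HH_0$ is defined by $\fa(\cG F,v)=(\cM F,v)$ for all $v\in\VV$. Norms of solution operators refer to $\HH\to\HH$.

\subsection{Meshes and model of computation}
Let $\cT_0,\cT_1,\dots$ be a shape-regular family of simplicial meshes obtained by uniform dyadic refinement. We include the boundary facets in $\cT_k$ and call both kinds of elements \emph{cells}. The cells of $\cT_k$ partition $X$, have diameter at most $c_02^{-k}$, and have at most $2^d$ children. Let $V_k\subset\VV$ be the space of continuous piecewise affine functions, with nodal basis $\varphi_z$, $z\in\cN_k$. Further, $\LL_k\subset\LL$ consists of the cellwise constant fields, and $\Pi_k$ is the orthogonal projection onto it. Note that $\D V_k\subset\LL_k\subset\LL_{k+1}$.

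We fix a reference level $L$, set $h\coloneqq2^{-L}$, and write $\cG_h$ for the Galerkin approximation of $\cG$ in $V_L$. As usual in the LOD, we first compare with $\cG_h$. The space $V_L$ is never set up.

An algorithm knows $\cT_0$ and $\alpha$, and it may evaluate $A$ at points of its choice. One evaluation, one elementary operation on real numbers, and one uniform random number each have cost one. A cell is addressed by its chain of ancestors. Finding its neighbors, or retrieving data stored for it, then has a cost polynomial in its level.

The constants $c$, $C$, including the one in~\eqref{eq:Theta}, and the constants hidden in $\lesssim$ and $\simeq$ depend only on $\Omega$, the mesh family, and $\alpha$. They may change from line to line.

\section{Multilevel Representation}\label{sec:multilevel}
\subsection{A multilevel iteration}
For a damping parameter $\omega>0$ and $z\in\cN_k$, let $w_z\coloneqq\omega\,4^{-k}\|\varphi_z\|^{-2}$. We define
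\[
 P_kF\coloneqq\sum_{z\in\cN_k}w_z(F,\varphi_z)\varphi_z,\qquad
 C_k\xi\coloneqq\sum_{z\in\cN_k}w_z(\xi,\D\varphi_z)\varphi_z,\qquad B_k\coloneqq\D C_k .
\]
The operator $B_k$ is self-adjoint on $\LL$, and we have $C_k=C_k\Pi_k$ and $B_k=\Pi_kB_k\Pi_k$. The stability of the nodal basis in $\HH$ and the inverse inequality give
\begin{equation}\label{eq:scaling}
 \|P_k\|\lesssim4^{-k},\qquad\|C_k\|\lesssim2^{-k},\qquad\|\D v\|\lesssim2^k\|v\|\quad\text{for }v\in V_k.
\end{equation}
The following form of the classical multilevel estimates is proved in Appendix~\ref{app:bpx}.

\begin{lemma}\label{lem:bpx}
There is a choice $\omega\simeq1$ with the following properties.
\begin{enumerate}
\item[(a)] $B_k\ge0$ and $\sum_{k=0}^LB_k\le I$ for every $L$.
\item[(b)] $\|B_i\xi\|\lesssim2^{(k-i)/2}\|\xi\|$ for $\xi\in\LL_k$ and $i\ge k$.
\item[(c)] $\sum_{k=0}^L(B_kA\D v,A\D v)\ge c\,\fa(v,v)$ for $v\in V_L$.
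\end{enumerate}
\end{lemma}

For $0\le j\le L+1$, the iteration on the levels $j,\dots,L$ acts on fields and on functions through
\[
 T_j\coloneqq I-\sum_{k=j}^LB_kA\ \text{ on }\LL,\qquad
 R_j\coloneqq I-\sum_{k=j}^LC_kA\D\ \text{ on }V_L .
\]
We have $\D R_j=T_j\D$. By (a), $T_j$ is a self-adjoint contraction for the inner product $(A\,\cdot\,,\cdot\,)$. By (c), $T_0$ has norm at most $1-c$ on $\D V_L$.

\subsection{Effective kernels}
The \emph{effective kernel} of level $k$ and order $n$ is the operator
\[
 K_{k,n}\coloneqq\Pi_kA\,T_k^n\,\Pi_k\quad\text{on }\LL_k .
\]
It has norm at most one. For $n=0$ it is the cellwise mean of $A$. We collect all orders in formal power series in a variable $\zeta$,
\[
 S_k\coloneqq(I-\zeta T_k)^{-1}=\sum_{n\ge0}\zeta^nT_k^n,\qquad
 K_k\coloneqq\Pi_kAS_k\Pi_k,\qquad U_k\coloneqq I-\zeta B_kK_k .
\]
Thus $U_k$ acts on series with coefficients in $\LL_k$, and $S_{L+1}=(1-\zeta)^{-1}$.

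\begin{lemma}[product formula]\label{lem:product}
For $0\le j\le k\le L$ we have, on $\LL_j$,
\begin{equation}\label{eq:product}
 S_j=S_{k+1}U_k\cdots U_j,\qquad U_k\cdots U_j=I-\zeta\sum_{i=j}^kB_iAS_j .
\end{equation}
\end{lemma}
\begin{proof}
From $S_k^{-1}-S_{k+1}^{-1}=\zeta B_kA$ we get $S_k=S_{k+1}(I-\zeta B_kAS_k)$. On $\LL_k$ the last factor equals $U_k$, because $B_k=B_k\Pi_k$. Since $U_k$ maps into $\LL_k\subset\LL_{k+1}$, the first identity follows by induction. The second one results from $S_{k+1}^{-1}=S_j^{-1}-\zeta\sum_{i=j}^kB_iA$.
\end{proof}

For $k=L$, the formula expresses $T_j^n$ on $\LL_j$ through a single sweep from coarse to fine levels. Due to the factor $\zeta$ in $U_k$, this sweep uses only kernels of order less than $n$.

The solution operator can be expressed by the same sweeps. Let $\Psi_j=\sum_n\zeta^n\Psi_{j,n}$, where $\Psi_{j,n}$ is the restriction of $R_j^n$ to $V_{\min\{j,L\}}$.

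\begin{lemma}\label{lem:rep}
We have
\begin{equation}\label{eq:Psi}
 \Psi_jv=\frac1{1-\zeta}\Big(v-\zeta\sum_{i=j}^LC_iK_iU_{i-1}\cdots U_j\D v\Big).
\end{equation}
Moreover, for $F\in\HH_0$, $u=\cG_hF$, and $N\ge1$,
\begin{equation}\label{eq:rep}
 u-R_0^Nu=\sum_{k=0}^L\ \sum_{s+t=N-1}\ \sum_{z\in\cN_k}w_z\,(F,\Psi_{k,t}\varphi_z)\,\Psi_{k+1,s}\varphi_z ,
\end{equation}
and $\|\cM R_0^Nu\|\lesssim(1-c)^N\|F\|$.
\end{lemma}
\begin{proof}
By definition, $R_j^nv=v-\sum_{i=j}^LC_iA\sum_{s<n}T_j^s\D v$. Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:flux}
 \Pi_iAS_j=K_iU_{i-1}\cdots U_j\quad\text{on }\LL_j,
\end{equation}
and~\eqref{eq:Psi} follows. Next, we sum the identity
\[
 R_{k+1}^N-R_k^N=\sum_{s+t=N-1}R_{k+1}^s\,C_kA\D\,R_k^t
\]
over $k$ and apply it to $u$. Since $R_k$ is symmetric with respect to $\fa$, we have $\fa(R_k^tu,\varphi_z)=(F,R_k^t\varphi_z)$. This proves~\eqref{eq:rep}. The last estimate follows from the contraction property of $T_0$ and the Poincar\'e inequality.
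\end{proof}

\subsection{Locality}\label{sec:local}
We fix $N\ge1$ and compute modulo $\zeta^{N+1}$, or modulo a lower power. For $y=\sum_n\zeta^ny^{(n)}$ we set $|y|^2\coloneqq\sum_n\|y^{(n)}\|^2$, and $|y|_W$ is the same norm on a subset $W\subset X$. The induced norm of an operator series is at most the sum of the norms of its coefficients.

An orthonormal basis of $\LL_k$ is given by the fields $\eta=\mu(Q)^{-1/2}1_Qe$. Here $Q\in\cT_k$, and $e$ runs through an orthonormal basis of the tangent space of $Q$. The \emph{entries} of $K_{k,n}$ are the numbers $(AT_k^n\eta,\eta')$.

The operator $B_i$ enlarges supports by at most $2c_02^{-i}$. Hence an entry of $K_{k,n}$ vanishes if its two cells are more than $2c_0n2^{-k}$ apart. We call any series $\tilde K_k$ with this pattern of zeros \emph{banded}, and we write $\tilde U_k\coloneqq I-\zeta B_k\tilde K_k$. Such a $\tilde U_k$ enlarges supports by at most $4c_0N2^{-k}$.

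The \emph{window} $W(Q)$ of $Q\in\cT_k$ is the union of the cells of $\cT_k$ within distance $5c_0N2^{-k}$ of $Q$. With $\Lambda\coloneqq CN^{d+2}$, the following holds on all levels.
\begin{enumerate}
\item[(L1)] The series $U_k\cdots U_j$, $K_k$, $AS_k$, and $(1-\zeta)^{-1}$ have norm at most $\Lambda$.
\item[(L2)] Each cell lies in at most $\Lambda$ windows of its level.
\item[(L3)] Let $\tilde K_k$ be banded. If its entries differ from those of $K_k$ by at most $\delta$, then $\|\tilde K_k-K_k\|\le\Lambda\delta$. If they are independent unbiased estimates with variance at most $\delta^2$, then $\E|(\tilde K_k-K_k)y|^2\le\Lambda\delta^2|y|^2$ for deterministic $y$.
\item[(L4)] Let $\tilde K_k$ be banded and let $Q\in\cT_k$ be a child of $Q'$. Then $\tilde U_ky$ on $W(Q)$ is determined by $y$ on $W(Q')$ and by $O(\Lambda^2)$ entries of $\tilde K_k$.
\end{enumerate}
For the products in (L1), we use the second identity in~\eqref{eq:product} and Lemma~\ref{lem:bpx}(a). In particular, the bound does not grow with the number of factors. Properties (L2) and (L3) hold because each window, and each row and column of the band of a given order, involves $O(N^d)$ cells. For (L4), only values of $y$ within distance $(5N+1+4N)c_02^{-k}\le5c_0N2^{-(k-1)}$ of $Q$ enter.

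\section{Sampling of the Effective Kernels}\label{sec:sampling}
\subsection{Random sweeps}
We first show that a sweep is stable under independent errors in the kernels. Set $M\coloneqq\lceil2(L+1)\Lambda^3\rceil$. A \emph{random family} is a collection of banded series $\hat K_k$, $k\le L$, whose entries are independent unbiased estimates of those of $K_k$ with variance at most $1/M$. We write $\hat U_k\coloneqq I-\zeta B_k\hat K_k$.

\begin{lemma}\label{lem:sweep}
For $j\le k\le L$ and a deterministic series $y$ with coefficients in $\LL_j$,
\[
 \E\,\hat U_k\cdots\hat U_jy=U_k\cdots U_jy,\qquad \E\,|\hat U_k\cdots\hat U_jy|^2\le2\Lambda^2|y|^2 .
\]
\end{lemma}
\begin{proof}
With $y_{j-1}\coloneqq y$ and $y_i\coloneqq\hat U_iy_{i-1}$ we have
\[
 y_k=U_k\cdots U_jy+\sum_{i=j}^kU_k\cdots U_{i+1}(\hat U_i-U_i)y_{i-1}.
\]
Given the kernels of the levels below $i$, the $i$-th summand has mean zero. This proves the first claim and shows that all terms are orthogonal in mean square. By (L1) and (L3),
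\[
 \E|y_k|^2\le\Lambda^2|y|^2+\Lambda^3M^{-1}\sum_{i=j}^k\E|y_{i-1}|^2 .
\]
The second claim follows by induction on $k$.
\end{proof}

\subsection{Doubling the order}
The next result is the key step. Its cost bound depends on the reference mesh only through the number $L$ of levels.

\begin{proposition}\label{prop:kernel}
Let $0\le j\le L$ and $0\le n\le N$. Every entry of $K_{j,n}$ has an unbiased estimator with variance at most one and expected cost at most
\[
 (N+L+1)^{C\log(n+2)} .
\]
\end{proposition}
\begin{proof}
We argue by induction on $n$, for all levels at once. For $n=0$, it suffices to evaluate $A$ at one uniformly distributed point of the cell.

Let $n\ge1$ and $m\coloneqq\lceil n/2\rceil$. For basis fields $\eta,\eta'\in\LL_j$, the symmetry of $T_j$ gives
\begin{equation}\label{eq:double}
 (AT_j^n\eta,\eta')=(AT_j^m\eta,\,T_j^{n-m}\eta').
\end{equation}
We compute modulo $\zeta^{m+1}$. Then the sweeps involve only kernels of order at most $m-1\le(n-1)/2$. Averaging $M$ runs of the estimator for each of their entries, we obtain a random family $\hat K_k$. Let $\hat K_k'$ be an independent copy. An entry is generated only when it is first needed, and it is then stored.

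\emph{Step 1: a random integral.} For $j\le k\le L$ we define
\[
 y_k\coloneqq\hat U_k\cdots\hat U_j\frac{\eta}{1-\zeta},\qquad
 y_k'\coloneqq\hat U_k'\cdots\hat U_j'\frac{\eta'}{1-\zeta}.
\]
Let $\xi\in\LL_L$ be the coefficient of $\zeta^m$ in $y_L$, and let $\xi'\in\LL_L$ be that of $\zeta^{n-m}$ in $y_L'$. By Lemmas~\ref{lem:product} and~\ref{lem:sweep},
\begin{equation}\label{eq:moments}
 \E\xi=T_j^m\eta,\qquad\E\xi'=T_j^{n-m}\eta',\qquad \E|y_k|^2\le2\Lambda^3,\qquad\E|y_k'|^2\le2\Lambda^3.
\end{equation}
In each cell $Q^*\in\cT_L$ we take an independent uniformly distributed point $x_{Q^*}$. For a cell $Q$ of level $k\ge j$ we set
\[
 Z_Q\coloneqq\sum_{Q^*\in\cT_L,\ Q^*\subset Q}\mu(Q^*)\,(A\xi\cdot\xi')(x_{Q^*}),\qquad
 \pi_Q\coloneqq|y_k|_{W(Q)}\,|y_k'|_{W(Q)},
\]
and $Z\coloneqq\sum_{Q\in\cT_j}Z_Q$. Since $\xi$ and $\xi'$ are independent and cellwise constant, $\E Z$ equals the entry~\eqref{eq:double}. Furthermore, $|Z_Q|\le\|\xi\|_{L^2(Q)}\|\xi'\|_{L^2(Q)}$, and thus $\E Z^2\le4\Lambda^6$.

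The quantity $\pi_Q$ predicts the size of $Z_Q$ without looking at finer levels. Indeed, by (L4), $y_L$ agrees on $Q$ with $\hat U_L\cdots\hat U_{k+1}(1_{W(Q)}y_k)$, and likewise for $y_L'$. Let $\mathcal F_k$ be generated by the random kernels of the levels up to $k$. Lemma~\ref{lem:sweep} and the independence of the two families yield
\begin{equation}\label{eq:predict}
 \E[Z_Q^2\mid\mathcal F_k]\le4\Lambda^4\pi_Q^2 .
\end{equation}
On the other hand, (L2) and~\eqref{eq:moments} give
\begin{equation}\label{eq:mass}
 \E\sum_{Q\in\cT_k}\pi_Q\le\Lambda\,\E\big[|y_k|\,|y_k'|\big]\le2\Lambda^4 .
\end{equation}

\emph{Step 2: a branching process.} We define probabilities recursively by $p_Q\coloneqq\min\{p_{Q'},\pi_Q\}$, where $Q'$ is the parent of $Q$. On level $j$ we put $p_{Q'}\coloneqq1$ and regard all parents as alive. The algorithm descends through the levels $j,\dots,L$. It \emph{examines} each child $Q$ of a living cell $Q'$ as follows.
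\begin{enumerate}
\item It computes $y_k$ and $y_k'$ on $W(Q)$, which is possible by (L4).
\item It keeps $Q$ alive with probability $p_Q/p_{Q'}$, using an independent coin.
\end{enumerate}
On level $j$, only the $O(\Lambda)$ cells near the support of $\eta$ are examined, since $\pi_Q=0$ for all others. The output is $Y_L$, where
\[
 Y_k\coloneqq\sum_{Q\in\cT_k\text{ alive}}Z_Q/p_Q .
\]
Computing $Y_L$ takes one further evaluation of $A$ for each living cell of level $L$. The other $Y_k$ appear only in the analysis.

\emph{Step 3: mean and variance.} We condition on all random kernels and all points $x_{Q^*}$. Then $Q$ is alive with probability $p_Q$. If $p_Q=0$, then $\pi$ vanishes for $Q$ or for one of its ancestors, and $Z_Q=0$ by (L4). Hence $Z,Y_j,\dots,Y_L$ is a martingale with respect to the coins. Its increment on level $k$ has variance
\[
 \sum_{Q\in\cT_k,\ p_Q>0}Z_Q^2\Big(\frac1{p_Q}-\frac1{p_{Q'}}\Big)\le\sum_{Q\in\cT_k,\ \pi_Q>0}\frac{Z_Q^2}{\pi_Q},
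\]
because a summand on the left is nonzero only if $p_Q=\pi_Q$. We now remove the conditioning and use~\eqref{eq:predict} and~\eqref{eq:mass}. This gives
\[
 \E Y_L=\E Z,\qquad\E Y_L^2\le4\Lambda^6+8(L+1)\Lambda^8 .
\]
The average of $\lceil12(L+1)\Lambda^8\rceil$ independent copies of $Y_L$ is the desired estimator.

\emph{Step 4: cost.} Since $p_Q\le\pi_Q$, the bound~\eqref{eq:mass} shows that the expected number of examined cells is $O((L+1)\Lambda^4)$. Each of them needs $O(\Lambda^2M)$ runs of estimators of lower order, and further work which is polynomial in $N$ and $L$. Whether a cell of level $k$ is examined depends only on kernels and coins of coarser levels. This event is therefore independent of the cost of the runs on level $k$.

Let $\gamma_n$ be the largest expected cost for orders up to $n$. We have shown that
\[
 \gamma_0\le(N+L+1)^C,\qquad\gamma_n\le(N+L+1)^C\,\gamma_{\lfloor(n-1)/2\rfloor}.
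\]
This recursion has depth at most $\log_2(n+1)$, which proves the claim.
\end{proof}

\section{Error and Cost Analysis}\label{sec:error}
\subsection{The solution operator}
In~\eqref{eq:Psi}, an error in a kernel of level $k$ is damped by the factor $\|C_k\|\lesssim2^{-k}$. The few kernel entries on coarse levels therefore have to be accurate, while the many entries near the scale $H$ may be crude. This leads to the main result. Recall the definition of $\Theta$ in~\eqref{eq:Theta}.

\begin{theorem}\label{thm:main}
Let $0<H\le1/16$ and $0<\theta\le1/2$. There is a randomized algorithm which, for every measurable coefficient $A$ as in Section~\ref{sec:model}, has cost at most
\[
 H^{-d}\,\Theta(H,h)\,\log(1/\theta)
\]
and returns an operator $\tG$ such that, with probability at least $1-\theta$,
\[
 \|\cG_hF-\tG F\|\le H\,\|F\|\qquad\text{for all }F\in\HH .
\]
The operator $\tG$ maps into a space $V_J$ with $2^{-J}\ge H|\log H|^{-C}$. Given the load vector of $F$ in $V_J$, the function $\tG F$ is computed in $H^{-d}|\log H|^C$ operations, without further evaluations of $A$.
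\end{theorem}
\begin{proof}
Let $N\coloneqq\lceil C_1\log(1/H)\rceil$, and let $J$ be the smallest integer with $C_1(J+1)^2\Lambda^72^{-J}\le H$. The constant $C_1$ is fixed below. Then $J\lesssim N$ and $2^J\le H^{-1}|\log H|^C$. If $J>L$, all sums over levels stop at $L$.

\emph{Step 1: offline phase.} We estimate every entry in the band of $K_{k,n}$, for $k\le J$ and $n\le N$, up to the error
\[
 \delta_k\coloneqq2^{k-J}/(4\Lambda^2).
\]
For this, we average $\lceil16\delta_k^{-2}\rceil$ runs of the estimator from Proposition~\ref{prop:kernel}. We abort and return zero if the cost exceeds $16$ times the bound for its expectation. By the inequalities of Chebyshev and Markov, the error is at most $\delta_k$ with probability at least $7/8$.

There are $O(\Lambda2^{kd})$ entries on level $k$. Taking the median of $O(N+\log(1/\theta))$ repetitions for each of them, all errors are within their tolerances with probability at least $1-\theta$. We call the resulting banded series $\tilde K_k$. Since $d\ge2$, the total cost is at most
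\begin{equation}\label{eq:cost}
 \Theta(H,h)\log(1/\theta)\sum_{k\le J}2^{kd}\,4^{J-k}\le\Theta(H,h)\log(1/\theta)\,(J+1)\,2^{Jd}.
\end{equation}
This is of the stated form after enlarging the constant in $\Theta$.

\emph{Step 2: online phase.} For $j\le J+1$, we define $\tilde\Psi_j$ by~\eqref{eq:Psi}, with $\tilde K_i$, $\tilde U_i$ in place of $K_i$, $U_i$, and with the sum restricted to $i\le J$. We set
\[
 \tG F\coloneqq\cM\sum_{k\le J}\ \sum_{s+t=N-1}\ \sum_{z\in\cN_k}w_z\,(\cM F,\tilde\Psi_{k,t}\varphi_z)\,\tilde\Psi_{k+1,s}\varphi_z\in V_J.
\]
Each $\tilde\Psi_j$ is a sweep through banded matrices on the levels up to $J$. The inner products are obtained from the load vector by the transposed sweep. Thus $\tG F$ is computed in $N^C2^{Jd}$ operations.

\emph{Step 3: error.} Assume that all entries are within their tolerances. We claim that
\[
 \|\tilde U_i\cdots\tilde U_j-U_i\cdots U_j\|\le4\Lambda^3\delta_i\le\Lambda\qquad\text{for }j\le i\le J.
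\]
The difference equals $\sum_{l=j}^iU_i\cdots U_{l+1}(\tilde U_l-U_l)\tilde U_{l-1}\cdots\tilde U_j$. By induction on $i$, (L1), and (L3), the $l$-th summand has norm at most $2\Lambda^3\delta_l$, and the claim follows. Consequently,
\[
 \|\tilde K_i\tilde U_{i-1}\cdots\tilde U_j-K_iU_{i-1}\cdots U_j\|\le6\Lambda^4\delta_i .
\]
By~\eqref{eq:flux}, the exact product has norm at most $\Lambda$. With~\eqref{eq:scaling} we obtain $|\Psi_jv|\lesssim\Lambda^2\|v\|$ and
\[
 |(\tilde\Psi_j-\Psi_j)v|\lesssim\Lambda\Big(\sum_{i\le J}2^{-i}\Lambda^4\delta_i+\sum_{i>J}2^{-i}\Lambda\Big)2^j\|v\|
 \lesssim(J+1)\Lambda^32^{j-J}\|v\| .
\]
In particular, $|\tilde\Psi_jv|\lesssim(J+1)\Lambda^3\|v\|$. The sum over $z$ in~\eqref{eq:rep} equals $\Psi_{k+1,s}P_k\Psi_{k,t}^*F$, with the adjoint taken in $\HH$. Since $\|P_k\|\lesssim4^{-k}$, Lemma~\ref{lem:rep} gives
\begin{align*}
 \|\cG_h-\tG\|&\lesssim(1-c)^N+N\sum_{k\le J}4^{-k}(J+1)^2\Lambda^62^{k-J}+N\sum_{k>J}4^{-k}\Lambda^4\\
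 &\lesssim(1-c)^N+(J+1)^2\Lambda^72^{-J}.
\end{align*}
For sufficiently large $C_1$, the error is at most $H$.
\end{proof}

\begin{remark}[Dirichlet problem]
The proofs use the boundary condition only through Lemma~\ref{lem:bpx} and the Poincar\'e inequality. They apply without change to $-\nabla\cdot(\kappa\nabla u)=f$ in $H^1_0(\Omega)$, with $X=\Omega$ and $\cM=I$.
\end{remark}

\begin{remark}[surface coefficient]
The estimator for an entry of level $k$, including its recursive calls, evaluates $A$ only within distance $CN^22^{-k}$ of its cells. Hence only $N^C2^{k(d-1)}$ entries of level $k$ involve $a$. As in~\eqref{eq:cost}, the surface coefficient is evaluated at most $H^{-\max\{d-1,2\}}\Theta(H,h)\log(1/\theta)$ times.
\end{remark}

\subsection{Exact solution and parabolic problem}
To compare with the exact solution, we need to specify the finest scale of the coefficient.

\begin{assumption}[finest scale]\label{ass:eps}
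For a known $\eps=2^{-\ell}$, the restriction of $A$ to each cell of $\cT_\ell$ is Lipschitz continuous with constant $1/\eps$.
\end{assumption}

This covers arbitrary cellwise constant coefficients as well as smooth oscillatory ones. Nothing is assumed on the scales above $\eps$. The following lemma is proved in Appendix~\ref{app:fine}.

\begin{lemma}\label{lem:fine}
Under Assumption~\ref{ass:eps}, we have $\|\cG-\cG_h\|\le H/2$ for $L=\ell+\lceil C\log^2(1/H)\rceil$.
\end{lemma}

Applying Theorem~\ref{thm:main} with this $L$ and tolerance $H/2$, we obtain~\eqref{eq:Theta}.

\begin{corollary}\label{cor:exact}
Under Assumption~\ref{ass:eps}, Theorem~\ref{thm:main} holds with $\cG$ in place of $\cG_h$ and with cost $H^{-d}\,\Theta(H,\eps)\log(1/\theta)$.
\end{corollary}

The same offline phase serves the parabolic problem. Let $\Pi$ be the orthogonal projection of $\HH$ onto $V_J\cap\HH_0$, and set $\cG_H\coloneqq\frac12(\tG+\tG^*)+2H\Pi$. The semi-discrete scheme seeks $u_H(t)\in V_J\cap\HH_0$ such that
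\begin{equation}\label{eq:semi}
 \cG_H\dot u_H+u_H=\cG_HF,\qquad u_H(0)=\Pi u_0 .
\end{equation}

\begin{corollary}
Assume $\|\cG-\tG\|\le H$. Then~\eqref{eq:semi} is uniquely solvable for all $u_0\in\HH_0$ and $F\in W^{1,1}(0,T;\HH_0)$, and the solution $u$ of~\eqref{eq:weak} with $u(0)=u_0$ satisfies
\[
 \|u(t)-u_H(t)\|\lesssim H\Big(t^{-1}\|u_0\|+\|F(0)\|+\int_0^t\|\dot F(s)\|\,\mathrm ds\Big).
\]
\end{corollary}
\begin{proof}
We use the standard resolvent argument, cf.~\cite{Tho06}. Since $\tG=\Pi\tG\Pi$, the operator $\cG_H$ is positive definite on $V_J\cap\HH_0$ and vanishes on its orthogonal complement. Moreover, $\|\cG-\cG_H\|\le3H$. The evolution operators $E(t)$ of~\eqref{eq:weak} and $E_H(t)$ of~\eqref{eq:semi} have the Laplace transforms $\cG(I+\sigma\cG)^{-1}$ and $\cG_H(I+\sigma\cG_H)^{-1}$. Their difference is
\[
 (I+\sigma\cG)^{-1}(\cG-\cG_H)(I+\sigma\cG_H)^{-1},
\]
which has norm at most $6H$ for $|\arg\sigma|\le3\pi/4$. We invert the transform along the boundary of $\{|\arg\sigma|\le3\pi/4,\ |\sigma|\ge1/t\}$ and obtain
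\[
 \|E(t)-E_H(t)\|\lesssim H/t,\qquad\Big\|\int_0^t(E-E_H)(s)\,\mathrm ds\Big\|\lesssim H .
\]
The claim follows from Duhamel's formula after an integration by parts.
\end{proof}

\subsection{Quantities of interest}
A single linear output can be computed at the Monte Carlo rate.

\begin{theorem}\label{thm:qoi}
Let $0<H\le1/16$, and let $F,F'\in\HH_0$ be bounded by one and accessible through point evaluations. Then $(F',\cG_hF)$ can be estimated with root mean square error $H$ at expected cost $H^{-2}\,\Theta(H,h)$.
\end{theorem}
\begin{proof}
Take $N\simeq\log(1/H)$. By Lemma~\ref{lem:rep}, $(F',\cG_hF)$ equals, up to an error $H/2$, the sum of the $(L+1)N$ numbers
\[
 I_{k,s,t}\coloneqq\sum_{z\in\cN_k}w_z(F,\Psi_{k,t}\varphi_z)(F',\Psi_{k+1,s}\varphi_z),\qquad s+t=N-1 .
\]
Proposition~\ref{prop:kernel} provides two independent random families. Inserting them into~\eqref{eq:Psi}, we obtain $\hat\Psi_j$ and $\hat\Psi_j'$. Each term in~\eqref{eq:Psi} is then a product of independent factors, so that both are unbiased. Lemma~\ref{lem:sweep}, (L3), and~\eqref{eq:scaling} give $\E|\hat\Psi_jv|^2\le\Lambda^C\|v\|^2$.

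For $z\in\cN_k$, the series $\hat\Psi_k\varphi_z$ and $\hat\Psi_{k+1}'\varphi_z$ are supported in a union $W_z$ of cells of $\cT_k$ within distance $CN2^{-k}$ of $z$. Each point lies in $O(N^d)$ of these sets. Draw $x$ uniformly from $X$ and $x_z$ uniformly from $W_z$, all independently, and let
\[
 Y\coloneqq\mu(X)\sum_{z:\,x\in W_z}w_z\,\mu(W_z)\,\big(F\,\hat\Psi_{k,t}\varphi_z\big)(x)\,\big(F'\,\hat\Psi'_{k+1,s}\varphi_z\big)(x_z).
\]
Then $\E Y=I_{k,s,t}$. The Cauchy--Schwarz inequality and $w_z\|\varphi_z\|^2\le\omega$ give
\[
 \E Y^2\le\Lambda^C\sum_{z\in\cN_k}w_z^2\|\varphi_z\|^4\mu(W_z)\le\Lambda^{C}.
\]
By (L4), a point value is computed in the windows of the cells which contain the point. This needs $O((L+1)\Lambda^2)$ kernel entries. Averaging $H^{-2}(N+L+1)^C$ copies of $Y$ for each $(k,s,t)$ completes the proof.
\end{proof}

\section{Lower Bounds}\label{sec:lower}
We now show that Corollary~\ref{cor:exact} is close to optimal, even if only the evaluations of $A$ are counted.

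\begin{theorem}\label{thm:lower}
Let $\alpha<\beta$. There are $c,H_0,\eps_0>0$ such that the following holds for $H\le H_0$ and $\eps=2^{-\ell}\le\eps_0$. Suppose that an algorithm uses at most $q$ evaluations of $A$ and achieves $\|\cG-\tG\|\le H$ with probability at least $2/3$ for every $A$ which is cellwise constant on $\cT_\ell$. Then
\begin{enumerate}
\item[(a)] $q\ge c\,\eps^{-d}$ if the algorithm is deterministic,
\item[(b)] $q\ge c\min\{H^{-d},\eps^{-d}\}$,
\item[(c)] $q\ge c\log^{1/2}(1/\eps)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We rescale so that $\alpha<1<\beta$, and we take $a=I$ throughout. Fix a closed ball $B\subset\Omega$ and a function $v\in C_c^\infty(\Omega)$ with mean zero and $v=x_1$ on $B$. For $F\coloneqq(-\Delta v,0)\in\HH_0$ and $\kappa=I$, we have $\cG F=v$.

Let $\cP$ be the orthogonal projection of $\LL$ onto $\D\VV$. If $\kappa=(1+b)I$ with $b$ supported in $B$ and $|b|\le\tau\le1/2$, then $\D\cG F=(I+\cP b)^{-1}\D v$. The Neumann series gives
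\begin{equation}\label{eq:expansion}
 (F,\cG F)=\|\D v\|^2-\int_Bb\,\mathrm dx+\|\cP(be_1)\|^2+O(\tau^3).
\end{equation}
Below, $\tau$ is a sufficiently small fixed number.

\emph{Proof of \textup{(a)}.} Run the algorithm on $\kappa=I$. If $q<c\,\eps^{-d}$, the cells in $B$ which were never evaluated cover half of $B$. Set $b=\tau$ on these cells and $b=0$ elsewhere. The output does not change, but by~\eqref{eq:expansion} the value $(F,\cG F)$ changes by at least $c\tau$. This is impossible for small $H_0$.

\emph{Proof of \textup{(b)}.} Let $k\le\ell$ be the largest level with $2^{-k}\ge C_2H$, where $C_2$ is large. Choose $m\simeq2^{kd}$ nodes $z_i\in\cN_k$ whose basis functions have disjoint supports in $B$. For $\sigma\in\{\pm1\}^m$ let
\[
 v_\sigma\coloneqq v+\tau2^{-k}\sum_{i=1}^m\sigma_i\varphi_{z_i}.
\]
On each cell in these supports, the vector $p\coloneqq\nabla v_\sigma$ is constant and $r\coloneqq e_1-p=O(\tau)$. There we set
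\[
 \kappa\coloneqq I+|p|^{-2}(rp^T+pr^T)-|p|^{-4}(r\cdot p)\,pp^T=I+O(\tau),
\]
so that $\kappa p=e_1$. Elsewhere we set $\kappa=I$. Then $A\D v_\sigma=\D v$, which means $\cG F=\cM v_\sigma$. Each evaluation of $A$ depends on at most one sign.

If $\sigma$ and $\sigma'$ differ in $n$ places, then $\|\cM v_\sigma-\cM v_{\sigma'}\|\gtrsim\tau2^{-k}(n/m)^{1/2}$. For large $C_2$, any two sign vectors for which a given output is accurate thus differ in at most $m/8$ places. Now let $\sigma$ be uniformly distributed and suppose $q\le m/2$. Given all evaluations, at least $m/2$ signs are still independent and uniform. The output is then accurate with probability at most $1/2$, a contradiction.

\emph{Proof of \textup{(c)}.} We construct two random media with different effective behavior. Their anisotropy is spread over so many scales that it is hard to detect on any of them.

\emph{Step 1: the media.} Let $\lambda\coloneqq\frac12\log(1/\eps)$ and
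\[
 \varrho(r)\coloneqq\frac1\lambda\int_{\sqrt\eps}^1e^{-r^2/s^2}\,\frac{\mathrm ds}s,\qquad\text{so that}\quad
 -r\varrho'(r)=\frac{e^{-r^2}-e^{-r^2/\eps}}\lambda .
\]
Hence $0\le-r\varrho'(r)\le1/\lambda$ for all $r$, and $-r\varrho'(r)\ge1/(3\lambda)$ for $2\sqrt\eps\le r\le1$. For $y\in\R^d$ we define
\[
 \varrho_+(y)\coloneqq\varrho\big((|y|^2+y_1^2)^{1/2}\big),\qquad\varrho_-(y)\coloneqq\varrho\big((|y|^2+y_2^2)^{1/2}\big).
\]
These are covariance functions with $\varrho_\pm(0)=1$ and $|\varrho_+-\varrho_-|\le1/\lambda$.

Under the law $\mathbb P_\pm$, let $\gamma$ be a centered stationary Gaussian field with covariance $\varrho_\pm$. Let $\vartheta$ be an independent uniform angle, and let $\chi\ne0$ be a smooth radial function with $0\le\chi\le1$ and compact support in the interior of $B$. On a bulk cell $Q\in\cT_\ell$ with barycenter $x_Q$ we set
\[
 g_Q\coloneqq\gamma(x_Q)+n_Q,\qquad b\coloneqq\tau\chi(x_Q)\cos(g_Q+\vartheta),
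\]
where the $n_Q$ are independent standard Gaussians.

\emph{Step 2: the effective behavior differs.} We have $\E_\pm b=0$. The field $\bar b\coloneqq\tau e^{-1/2}\chi\cos(\gamma+\vartheta)$ has the covariance
\[
 \E_\pm[\bar b(x)\bar b(x')]=\tfrac12\tau^2\chi(x)\chi(x')\,e^{\varrho_\pm(x-x')-2}.
\]
Let $\bar b_\ell$ take the value $\bar b(x_Q)$ on $Q$. The covariances of $b$ and $\bar b_\ell$ differ only within single cells, by an amount which is the same under both laws. Moreover, $\E_\pm\|\bar b-\bar b_\ell\|^2\lesssim\eps$. With $\Delta\E\coloneqq\E_+-\E_-$, we deduce from~\eqref{eq:expansion} that
\[
 \Delta\E\,(F,\cG F)=\Delta\E\,\big(\cP(\bar be_1),\bar be_1\big)+O(\tau^3)+O(\sqrt\eps).
\]

Let $\cP_0\coloneqq\nabla\Delta^{-1}\operatorname{div}$ be the projection onto gradients in $\R^d$. For $\xi$ supported in $B$, the field $(\cP-\cP_0)\xi$ is harmonic in $\Omega$. Thus $\cP-\cP_0$ maps $L^2(B)^d$ boundedly into $L^\infty(B)^d$ and is a Hilbert--Schmidt operator there. Since the two covariances of $\bar b$ differ by $O(1/\lambda)$, we may replace $\cP$ by $\cP_0$ at the price of an error $O(1/\lambda)$.

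The $i$-th diagonal component of $\cP_0$ is the sum of $I/d$ and the singular integral with kernel $k_i(y)=c_d(|y|^2-dy_i^2)|y|^{-d-2}$, where $c_d>0$. Let $\chi_2\ge0$ be the autocorrelation of $\chi$, which is radial and positive near zero. Exchanging $y_1$ and $y_2$, we find
\begin{align*}
 \Delta\E\,\big(\cP_0(\bar be_1),\bar be_1\big)&=\frac{\tau^2}{2e^2}\int k_1\,(e^{\varrho_+}-e^{\varrho_-})\,\chi_2\,\mathrm dy\\
 &=\frac{\tau^2}{4e^2}\int(k_1-k_2)\,(e^{\varrho_+}-e^{\varrho_-})\,\chi_2\,\mathrm dy .
\end{align*}
Both differences in the last integral have the sign of $y_2^2-y_1^2$, so that the integrand is nonnegative. It is at least $c\lambda^{-1}|y|^{-d}$ on the part of the cone $|y_2|\ge\max\{2|y_1|,|y|/2\}$ where $2\sqrt\eps\le|y|\le c$. The integral is therefore bounded below independently of $\eps$. Fixing first $\tau$ and then $\eps_0$, we obtain
\begin{equation}\label{eq:gap}
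 \Delta\E\,(F,\cG F)\ge c_1>0 .
\end{equation}

\emph{Step 3: the media are hard to distinguish.} We may assume that the algorithm is told $\vartheta$, learns $g_Q$ when it evaluates $A$ in $Q$, and visits exactly $q$ different bulk cells. We condition on $\vartheta$ and on its random numbers.

Let $y\in\R^q$ be the sequence of answers, and let $\Sigma_\pm(y)$ be the covariance matrices of the $g_Q$ for the cells visited along $y$. The density $p_\pm(y)$ of the answers is the product of the conditional densities. It thus equals the centered Gaussian density with covariance $\Sigma_\pm(y)$, evaluated at $y$. Since $\Sigma_\pm\ge I$ and $\|\Sigma_+-\Sigma_-\|\le q/\lambda$, we have $\Sigma_\pm\le(1+q/\lambda)\Sigma_\mp$. Hence
\[
 \log\frac{p_+(y)}{p_-(y)}\le\frac q{2\lambda}\big(q+y^T\Sigma_+(y)^{-1}y\big).
\]
The last quadratic form is the sum of the $q$ squared standardized prediction errors. Under $\mathbb P_+$ it has mean $q$. The relative entropy of the two laws of $y$ is therefore at most $q^2/\lambda$. By Pinsker's inequality, their total variation distance is at most $q/\sqrt\lambda$.

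Finally, $(F,\cG F)$ lies in a fixed interval $[0,C]$. We repeat the algorithm a bounded number of times, take the median of the values $(F,\tG F)$, and project it onto this interval. For small $H_0$, the resulting estimator uses $O(q)$ evaluations and has mean absolute error at most $c_1/4$. By~\eqref{eq:gap}, its expectations under $\mathbb P_+$ and $\mathbb P_-$ differ by at least $c_1/2$. This requires $q\gtrsim\sqrt\lambda$.
\end{proof}

\section{Conclusion}
We have shown that the coarse behavior of an arbitrary uniformly elliptic medium can be computed without resolving its fine scales. The cost is the number of coarse unknowns times a factor $\eps^{-o(1)}$. Randomization is necessary for this, while scale separation is not.

Two limitations remain. First, these are complexity results. The powers of the logarithms in our construction are large, we have not implemented it, and we make no claim about its practical efficiency. Second, for fixed $H$ we have determined the cost only as lying between two powers of $\log(1/\eps)$. Whether the exponent has to grow like $\log\log(1/H)$ is left open.

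\begin{thebibliography}{WWAF06}
\bibitem[AHP21]{AltHP21} R.~Altmann, P.~Henning, and D.~Peterseim. Numerical homogenization beyond scale separation. \emph{Acta Numer.}, 30:1--86, 2021.
\bibitem[AKP19]{AndKP19} A.~Andoni, R.~Krauthgamer, and Y.~Pogrow. On solving linear systems in sublinear time. In \emph{Innovations in Theoretical Computer Science (ITCS)}, 2019.
\bibitem[AV21]{AltV21} R.~Altmann and B.~Verf\"urth. A multiscale method for heterogeneous bulk-surface coupling. \emph{Multiscale Model. Simul.}, 19, 2021. arXiv:2005.06320.
\bibitem[BDP26]{BalDP26} L.~Balazi, M.~Deiml, and D.~Peterseim. Quantum enhanced numerical homogenization. Preprint, 2026.
\bibitem[BL11]{BabL11} I.~Babu\v{s}ka and R.~Lipton. Optimal local approximation spaces for generalized finite element methods with application to multiscale problems. \emph{Multiscale Model. Simul.}, 9:373--406, 2011.
\bibitem[BPX90]{BraPX90} J.~H. Bramble, J.~E. Pasciak, and J.~Xu. Parallel multilevel preconditioners. \emph{Math. Comp.}, 55:1--22, 1990.
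\bibitem[DE98]{DorE98} M.~Dorobantu and B.~Engquist. Wavelet-based numerical homogenization. \emph{SIAM J. Numer. Anal.}, 35:540--559, 1998.
\bibitem[DP24]{DeiP24} M.~Deiml and D.~Peterseim. Quantum realization of the finite element method. arXiv:2403.19512, 2024.
\bibitem[DS99]{DahS99} W.~Dahmen and R.~Stevenson. Element-by-element construction of wavelets satisfying stability and moment conditions. \emph{SIAM J. Numer. Anal.}, 37:319--352, 1999.
\bibitem[EE03]{EE03} W.~E and B.~Engquist. The heterogeneous multiscale methods. \emph{Commun. Math. Sci.}, 1:87--132, 2003.
\bibitem[EGMN15]{EglGMN15} A.-C. Egloffe, A.~Gloria, J.-C. Mourrat, and T.~N. Nguyen. Random walk in random environment, corrector equation and homogenized coefficients: from theory to numerics, back and forth. \emph{IMA J. Numer. Anal.}, 35:499--545, 2015.
\bibitem[EHJK19]{EHJK19} W.~E, M.~Hutzenthaler, A.~Jentzen, and T.~Kruse. On multilevel Picard numerical approximations for high-dimensional nonlinear parabolic partial differential equations and high-dimensional nonlinear backward stochastic differential equations. \emph{J. Sci. Comput.}, 79:1534--1571, 2019.
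\bibitem[FL50]{ForL50} G.~E. Forsythe and R.~A. Leibler. Matrix inversion by a Monte Carlo method. \emph{Math. Tables Aids Comput.}, 4:127--129, 1950.
\bibitem[GP17]{GalP17} D.~Gallistl and D.~Peterseim. Computation of quasi-local effective diffusion tensors and connections to the mathematical theory of homogenization. \emph{Multiscale Model. Simul.}, 15:1530--1552, 2017.
\bibitem[HMP26]{HauMP26} M.~Hauck, C.~Ma, and D.~Peterseim. Local approximation of $A$-harmonic functions and the super-localization conjecture. arXiv:2610.25230, 2026.
\bibitem[HP23]{HauP23} M.~Hauck and D.~Peterseim. Super-localization of elliptic multiscale problems. \emph{Math. Comp.}, 92:981--1003, 2023.
\bibitem[HS05]{HoaS05} V.~H. Hoang and C.~Schwab. High-dimensional finite elements for elliptic problems with multiple scales. \emph{Multiscale Model. Simul.}, 3:168--194, 2005.
\bibitem[KL17]{KovL17} B.~Kov\'acs and C.~Lubich. Numerical analysis of parabolic problems with dynamic boundary conditions. \emph{IMA J. Numer. Anal.}, 37:1--39, 2017.
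\bibitem[Knu75]{Knu75} D.~E. Knuth. Estimating the efficiency of backtrack programs. \emph{Math. Comp.}, 29:121--136, 1975.
\bibitem[KPY18]{KorPY18} R.~Kornhuber, D.~Peterseim, and H.~Yserentant. An analysis of a class of variational multiscale methods based on subspace decomposition. \emph{Math. Comp.}, 87:2765--2774, 2018.
\bibitem[MP14]{MalP14} A.~M{\aa}lqvist and D.~Peterseim. Localization of elliptic multiscale problems. \emph{Math. Comp.}, 83:2583--2603, 2014.
\bibitem[Osw94]{Osw94} P.~Oswald. \emph{Multilevel Finite Element Approximation}. Teubner, Stuttgart, 1994.
\bibitem[Owh17]{Owh17} H.~Owhadi. Multigrid with rough coefficients and multiresolution operator decomposition from hierarchical information games. \emph{SIAM Rev.}, 59:99--149, 2017.
\bibitem[Sav70]{Sav70} W.~J. Savitch. Relationships between nondeterministic and deterministic tape complexities. \emph{J. Comput. System Sci.}, 4:177--192, 1970.
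\bibitem[Tho06]{Tho06} V.~Thom\'ee. \emph{Galerkin Finite Element Methods for Parabolic Problems}. Springer, Berlin, second edition, 2006.
\bibitem[WWAF06]{WeiWAF06} A.~Wei{\ss}e, G.~Wellein, A.~Alvermann, and H.~Fehske. The kernel polynomial method. \emph{Rev. Mod. Phys.}, 78:275--306, 2006.
\end{thebibliography}

\appendix
\section{Multilevel estimates for the bulk-surface form}\label{app:bpx}
We use the following known result~\cite{Osw94,DahS99}. Let $Y$ be $H^1_0(\Omega)$ or $H^1(\Gamma)$. Every finite element function $v\in Y$ of level $L$ is a sum of finite element functions $v_k\in Y$ of the levels $k=0,\dots,L$ such that $\sum_k4^k\|v_k\|_{L^2}^2\lesssim\|v\|_Y^2$, uniformly in $L$.

\begin{proof}[Proof of Lemma~\ref{lem:bpx}]
Let $\xi\in\LL_k$ and $v\in V_i$ with $i\ge k$. Integration by parts on each cell of $\cT_k$ and the discrete trace inequality on level $i$ give
\begin{equation}\label{eq:scs}
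 |(\xi,\D v)|\lesssim2^{(i+k)/2}\|\xi\|\,\|v\| .
\end{equation}
With the inverse inequality and the Schur test, this implies
\begin{equation}\label{eq:upper}
 \Big\|\D\sum_kv_k\Big\|^2\lesssim\sum_k4^k\|v_k\|^2\qquad\text{for }v_k\in V_k .
\end{equation}
The stability of the nodal basis yields $4^k\|C_k\xi\|^2\lesssim\omega\,(B_k\xi,\xi)$ for every $\xi\in\LL$. Choosing $v_k=C_k\xi$ in~\eqref{eq:upper}, we obtain $\sum_kB_k\le C\omega I$, which is (a) for small $\omega$. Choosing $v=C_i\xi$ in~\eqref{eq:scs}, we obtain $(B_i\xi,\xi)\lesssim2^{k-i}\|\xi\|^2$. Since $0\le B_i\le I$, this proves (b).

For (c), we may assume that $v\in V_L$ has mean zero. We decompose its trace in $H^1(\Gamma)$ and extend the component of level $k$ by zero at the interior nodes of $\cT_k$. By~\eqref{eq:upper}, the sum of these extensions is bounded in $H^1(\Omega)$. The remainder lies in $H^1_0(\Omega)$ and is decomposed there. With the Poincar\'e inequality, we arrive at $v=\sum_kv_k$ with $\sum_k4^k\|v_k\|^2\lesssim\fa(v,v)$. Hence
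\[
 \fa(v,v)=\sum_{k}\sum_{z\in\cN_k}v_k(z)\,\fa(v,\varphi_z)\lesssim\fa(v,v)^{1/2}\Big(\sum_k(B_kA\D v,A\D v)\Big)^{1/2}.\qedhere
\]
\end{proof}

\section{The fine-scale error}\label{app:fine}
\begin{proof}[Proof of Lemma~\ref{lem:fine}]
Let $N\coloneqq\lceil C\log(1/H)\rceil$ and $L\ge\ell+(N+1)N$. Replacing $A$ by its cellwise mean on $\cT_{\ell+N}$ changes $A$ by $O(2^{-N})$ in $L^\infty$, and thus $\cG$ and $\cG_h$ by $O(2^{-N})$. We may therefore assume that $A$ maps $\LL_k$ into itself for all $k\ge\ell+N$.

Let $F\in\HH_0$, and let $u'$ be the Galerkin solution on a level $L'\ge L$. With $T\coloneqq I-\sum_{k\le L'}B_kA$ and $\eta\coloneqq\sum_{k\le L'}\D P_kF$, we have $(I-T)\D u'=\eta$ and hence $\D u'=\sum_{n\ge0}T^n\eta$. We set $\ell_n\coloneqq\ell+(n+1)N$ and define
\[
 \xi_0\coloneqq\sum_{k\le\ell_0}\D P_kF,\qquad\xi_{n+1}\coloneqq\xi_n-\sum_{k\le\ell_{n+1}}B_kA\xi_n\quad\text{for }n<N.
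\]
Then $\xi_n\in\D V_{\ell_n}$ and $A\xi_n\in\LL_{\ell_n}$. By~\eqref{eq:scaling} and Lemma~\ref{lem:bpx}(a), we have $\|\eta-\xi_0\|\lesssim2^{-N}\|F\|$ and $\|\xi_n\|\lesssim\|F\|$. Lemma~\ref{lem:bpx}(b) gives $\|\xi_{n+1}-T\xi_n\|\lesssim2^{-N/2}\|F\|$. Since $T$ is a contraction in the energy norm, by a factor $1-c$ on $\D V_{L'}$, we obtain
\[
 \Big\|\D u'-\sum_{n<N}\xi_n\Big\|\lesssim\big((1-c)^N+N^22^{-N/2}\big)\|F\| .
\]
The sum belongs to $\D V_L$ and does not depend on $L'$. As $\bigcup_kV_k$ is dense in $\VV$, the estimate persists for $\cG F$ in place of $u'$. C\'ea's lemma and the Poincar\'e inequality complete the proof.
\end{proof}
\end{document}
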